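\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\sep}{{\rm sep}}
\newcommand{\pit}{\pi^{\rm t}_1}
\newcommand{\pib}{\pi^{\rm b}_1}
\newcommand{\pinr}{\pi^{\rm nr}_1}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\surj}{\twoheadrightarrow}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\G}{{\mathbb G}}
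\renewcommand{\P}{{\mathbb P}}

\begin{document}
\title[Lefschetz theorem for tame fundamental groups]
{A Lefschetz theorem for tame fundamental groups without resolution of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
We prove the Lefschetz isomorphism for the tame fundamental group of a smooth
quasi-projective variety in positive characteristic, without assuming that the
variety has a smooth compactification. For this, we construct one normal
compactification on which the tameness of all covers can be tested. We deduce
that the unramified fundamental group of every function field is the
fundamental group of a smooth projective surface. As an application, we show
that the same is true for every smooth universally closed algebraic stack.
We also prove finite presentation for all universally closed stacks.
\end{quote}
\setcounter{tocdepth}{1}
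\tableofcontents

\section{Introduction}\label{sec:Intro}

\subsection{Motivation}
Let $k$ be an algebraically closed field of characteristic $p>0$. Most of what
is known about the tame fundamental group $\pit(X)$ of a smooth variety $X$
over $k$ requires $X$ to be the complement of a strict normal crossing divisor
in a smooth projective variety. Such a \emph{good compactification} is expected
to exist for every smooth quasi-projective variety, but this is open in
dimension at least four. The alterations of de Jong \cite{dJ} provide a
substitute in some problems. However, they change the fundamental group, and so
they do not directly yield statements which determine it exactly.

The Lefschetz isomorphism is a statement of this kind. Resolution of
singularities predicts that $\pit(X)$ is the tame fundamental group of a
surface in $X$. The aim of this paper is to prove this prediction
unconditionally.

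\subsection{Lefschetz for the tame fundamental group}
The Lefschetz theorem for the {\'e}tale fundamental group of a smooth
projective variety is due to Grothendieck \cite[Expos{\'e}~XII]{SGA2}. For open
varieties over the complex numbers, we refer to \cite{GM}. In characteristic
$p$, one has to restrict the ramification at infinity. For varieties with a
good compactification, Drinfeld \cite[Appendix~C]{Drinfeld} proved a
surjectivity theorem for curve sections. The isomorphism theorem is a special
case of the main result of Esnault and Kindler.

\begin{thm}[{\cite[Theorem~1.1]{EK}}]\label{thm:EK}
Let $Y$ be a smooth projective variety and $E\subset Y$ a strict normal
crossing divisor. Let $\Sigma\subset Y$ be a smooth complete intersection of
dimension at least two which is transversal to $E$. Then
$\pit(\Sigma\setminus E)\to\pit(Y\setminus E)$ is an isomorphism.
\end{thm}

Our first result does not need a good compactification.

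\begin{thm}\label{thm:Main-1}
Let $X$ be a smooth quasi-projective variety of dimension $d\ge2$ over $k$.
Then $X$ has a normal projective compactification $\ov X$ with the following
property. For every closed embedding $\ov X\subset\P^N_k$ and a general linear
subspace $\Lambda\subset\P^N_k$ of codimension $d-2$, the map
\[
\pit(X\cap\Lambda)\to\pit(X)
\]
is an isomorphism.
\end{thm}

Here `general' refers to the $k$-points of a dense open subset of the
Grassmannian. In particular, $k$ may be countable. In contrast with
characteristic zero, the conclusion is false for an arbitrary normal
compactification (see \S~\ref{sec:Example}).

\subsection{Testing tameness on one compactification}
Kerz and Schmidt \cite[Theorem~4.4]{KS} showed that a cover of $X$ is tame on
all curves if and only if it is tame along the boundary divisors of \emph{all}
normal compactifications. H{\"u}bner and Temkin \cite{HT} recently proved that
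such a cover is tame at all valuations. They also constructed, for each tame
cover, a compactification on which its inertia groups have order prime to $p$.
We need a statement in the opposite direction, with a compactification that is
independent of the cover.

\begin{thm}\label{thm:Main-2}
Let $X$ be a smooth quasi-projective variety over $k$. Then $X$ has a normal
projective compactification $\ov X$ such that a finite {\'e}tale cover of $X$
is tame if and only if it is tamely ramified along the prime divisors of
$\ov X$ contained in $\ov X\setminus X$.
\end{thm}

\subsection{Fundamental groups of surfaces}
For a finitely generated extension $K$ of $k$, let $\pinr(K)$ be the Galois
group of the maximal extension of $K$ which is unramified at all divisorial
valuations. If $K$ has a smooth proper model, then $\pinr(K)$ is the
fundamental group of this model. The next result shows that dropping the
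assumption of a smooth model or a good compactification produces no new groups.

\begin{thm}\label{thm:Main-3}
The following hold.
\begin{enumerate}
\item For every smooth variety $X$ over $k$, there are a smooth projective
surface $\Sigma$ over $k$ and a strict normal crossing divisor
$\Delta\subset\Sigma$ such that $\pit(X)\cong\pit(\Sigma\setminus\Delta)$.
\item For every finitely generated extension $K$ of $k$, there is a smooth
projective surface $\Sigma$ over $k$ such that $\pinr(K)\cong\pi_1(\Sigma)$.
\end{enumerate}
\end{thm}

Every group theoretic property proved in the presence of a good projective
compactification therefore holds for all smooth varieties. An example is the
finite presentation theorem of Esnault, Shusterman and Srinivas \cite{ESS}.
Finite generation was proved without this hypothesis by Achinger, H{\"u}bner,
Lara and Stix \cite{AHLS}. To our knowledge,
Theorems~\ref{thm:Main-1}--\ref{thm:Main-3} were previously available only
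where resolution of singularities is known or assumed.

\subsection{Universally closed stacks}
Grothendieck asked whether the fundamental group of a proper scheme over $k$
is finitely presented. This was proved for smooth projective varieties in
\cite{ESS} and in general by Lara, Srinivas and Stix \cite{LSS}. Chowdhury and
Modin \cite{CM} extended it to proper algebraic stacks with finite inertia.
Many moduli stacks, such as stacks of semistable bundles, are universally
closed but are not separated and have infinite stabilizers. Our last result
covers them.

\begin{thm}\label{thm:Main-4}
Let $\sX$ be a connected algebraic stack which is of finite type and
universally closed over $k$. Then the following hold.
\begin{enumerate}
\item $\pi_1(\sX)$ is finitely presented.
\item If $\sX$ is smooth, then $\pi_1(\sX)$ is the fundamental group of a
smooth projective surface over $k$.
\end{enumerate}
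\end{thm}

\subsection{Overview of proofs}
In \S~\ref{sec:Bir}, we attach to a variety $X$ a group $\pib(X)$, which would
be the tame fundamental group of a resolution of $X$. It specializes to both
$\pit(X)$ and $\pinr(K)$. It is defined by imposing one condition at each of
the infinitely many divisorial valuations of $k(X)$.

We show in \S~\ref{sec:Detect} that the prime divisors of a single model
suffice. The point is that, in a suitable quotient of the Galois group, the
inertia subgroups which have to be killed are finite and fall into finitely
many conjugacy classes (Proposition~\ref{prop:Finite}). An analogous finiteness
argument for the stabilizers of a stack is due to Noohi
\cite[\S\S~11--12]{Noohi}.

In \S~\ref{sec:Lef}, we extend covers from the generic surface section to the
function field of $X$. We use a family of curves with a base point, in the
manner of the classical method of Zariski and van Kampen. This argument
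controls the ramification only along the divisors of the chosen model, and
\S~\ref{sec:Detect} shows that this is enough. We then specialize to sections
defined over $k$. We prove Theorem~\ref{thm:Main-4} in \S~\ref{sec:Stacks}.

\subsection{Notations}
A variety is an integral separated scheme of finite type over an algebraically
closed field, which is $k$ unless we say otherwise. We write $X_\reg$ for its
regular locus and $G_F$ for the absolute Galois group of a field $F$. We
suppress base points. Generation and presentation of profinite groups are
meant in the topological sense, and all homomorphisms are continuous. A
\emph{good pair} $(Y,E)$ consists of a smooth projective variety $Y$ and a
possibly empty strict normal crossing divisor $E$. Algebraic stacks are assumed
to be quasi-separated.

\section{The birational tame fundamental group}\label{sec:Bir}
In this section, we shall define the group $\pib(X)$ and prove its elementary
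properties. We shall also recall the facts about good pairs that we use.

\subsection{Admissible homomorphisms}
Let $X$ be a variety of dimension $d$ with function field $K$. A valuation of
$K/k$ is \emph{divisorial} if it is nontrivial and its residue field has
transcendence degree $d-1$ over $k$. These are the valuations of the prime
divisors on the normal projective models of $K$
\cite[Chapter~VI, \S~14]{ZS}. We shall identify a prime divisor with its
valuation.

For a divisorial valuation $w$, let $P_w\subset I_w\subset G_K$ be the wild
inertia and the inertia groups. They are defined up to conjugation, and $P_w$
is the unique Sylow pro-$p$ subgroup of $I_w$. We put
\[
N_w=\begin{cases} I_w&\text{if $w$ has a center on $X$,}\\
P_w&\text{otherwise.}\end{cases}
\]

\begin{defn}
A homomorphism $\rho\colon G_K\to H$ to a profinite group is \emph{admissible
at} $w$ if $\rho(N_w)=1$. It is \emph{admissible} if this holds for all
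divisorial $w$. We let $\pib(X)$ be the maximal admissible quotient of $G_K$.
\end{defn}

If $X$ is proper, then $\pib(X)=\pinr(K)$. By Zariski-Nagata purity, a
homomorphism which is admissible at the prime divisors of $X_\reg$ factors
through $\pi_1(X_\reg)$. Hence $\pib(X)=\pit(X)$ if $X$ is smooth. By
\cite{KS} and \cite{HT}, it does not matter here whether tameness is defined by
divisors, by curves or by all valuations.

\begin{lem}\label{lem:Funct}
Let $k'/k$ be an algebraically closed extension and $X'$ a variety over $k'$
with function field $K'$. Let $f\colon X'\to X$ be a dominant morphism of
$k$-schemes.
\begin{enumerate}
\item The restriction to $K$ of a divisorial valuation of $K'/k'$ is trivial or
divisorial.
\item The map $G_{K'}\to G_K$ induces a homomorphism $\pib(X')\to\pib(X)$.
\item This is an isomorphism if $k'=k$ and $f$ is proper and birational.
\end{enumerate}
\end{lem}
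\begin{proof}
Let $w'$ be a divisorial valuation of $K'/k'$ and $w$ its restriction to $K$.
Put $d'=\dim(X')$, and choose $d'-1$ elements of $K'$ whose residues are
algebraically independent over $k'$. These elements and $K$ lie in the function
field $K_0$ of a model of $X'$ over a finitely generated subextension $k_0$ of
$k'/k$. The residue field of $w'|_{K_0}$ has transcendence degree at least
\[
\trdeg(k_0/k)+d'-1=\trdeg(K_0/k)-1
\]
over $k$. Its transcendence degree over the residue field of $w$ is at most
$\trdeg(K_0/K)$. The residue field of $w$ therefore has transcendence degree at
least $d-1$. This proves (1).

The map $G_{K'}\to G_K$ sends $I_{w'}$ into $I_w$ and $P_{w'}$ into $P_w$,
where $I_w=1$ if $w$ is trivial. If $w'$ has a center on $X'$, then $w$ has one
on $X$. This proves (2). Item (3) follows from the valuative criterion of
properness.
\end{proof}

\begin{lem}\label{lem:Inertia}
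Let $R\subset R'$ be an extension of discrete valuation rings with ramification
index one, whose residue extension is separable but not necessarily algebraic.
Then the induced maps on the inertia groups and on the wild inertia groups are
surjective.
\end{lem}
\begin{proof}
We can assume that $R$ and $R'$ are strictly henselian. Let $A$ be the integral
closure of $R$ in a finite separable extension of its fraction field. This is a
discrete valuation ring, finite over $R$, whose residue field is purely
inseparable over that of $R$. If $\varpi$ is a uniformizer of $A$, it follows
that $(A\otimes_RR')/(\varpi)$ is a field. Thus $A\otimes_RR'$ is a
one-dimensional Noetherian local ring with principal maximal ideal, and hence a
domain. This proves the first assertion. The second follows by taking the Sylow
pro-$p$ subgroups.
\end{proof}

\subsection{Recollection on good pairs}\label{sec:Good}
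We shall use the following standard facts. We refer to
\cite[Expos{\'e}~XIII, \S\S~2, 5]{SGA1} and \cite[Appendix~A]{LO}.

\begin{enumerate}
\item[(T1)] Let $(Y,E)$ be a good pair. If a Galois cover of $Y\setminus E$ is
tamely ramified along the components of $E$, then its inertia groups over all
points of $Y$ have order prime to $p$ (Abhyankar's lemma). In particular, the
cover is tame.
\item[(T2)] For a good pair $(Y,E)$, the group $\pit(Y\setminus E)$ is
invariant under algebraically closed extensions of the ground field.
\item[(T3)] Let $T$ be the spectrum of a complete regular local $k$-algebra
with residue field $k$. Let $t$ be its closed point and $\bar\eta$ a geometric
generic point. Let $\sY\to T$ be smooth and projective with geometrically
connected fibers, $\sE\subset\sY$ a relative strict normal crossing divisor,
and $\sU=\sY\setminus\sE$. If $\pit(\sU)$ classifies the covers which are tame
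along $\sE$, then the natural maps
\[
\pit(\sU_{\bar\eta})\surj\pit(\sU)\xleftarrow{\ \cong\ }\pit(\sU_t)
\]
are a surjection and an isomorphism, respectively.
\end{enumerate}

\section{A compactification which detects tameness}\label{sec:Detect}
The goal of this section is to prove Theorem~\ref{thm:Main-2}, together with
its version for $\pib(X)$ of a singular variety.

\subsection{Finiteness of inertia}
Suppose that a group acts on a scheme. The \emph{inertia group} $I(y)$ of a
point $y$ consists of the elements which fix $y$ and act trivially on its
residue field.

Let $Y$ be a normal variety with a faithful action of a finite group $G$, and
let $U\subset Y$ be a $G$-stable open subset. Let $M$ be a possibly infinite
Galois extension of $K=k(Y)^G$ containing $k(Y)$. The group $\Pi=\Gal(M/K)$
acts on the normalization $\wt Y$ of $Y$ in $M$. Put $\Pi_0=\Gal(M/k(Y))$. For
$\tilde y\in\wt Y$, we let $J(\tilde y)=I(\tilde y)$ if $\tilde y$ lies over
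$U$. Otherwise, we let $J(\tilde y)$ be a Sylow pro-$p$ subgroup of
$I(\tilde y)$.

\begin{lem}\label{lem:Strata}
Assume that $I(\tilde y)\cap\Pi_0$ has order prime to $p$ for all $\tilde y$,
and that it is trivial if $\tilde y$ lies over $U$. Then the groups
$J(\tilde y)$ are finite and fall into finitely many conjugacy classes in
$\Pi$.
\end{lem}
\begin{proof}
Let $y\in Y$ be the image of $\tilde y$. The group $\Pi_0$ acts transitively on
the points over $y$, and the stabilizer of $\tilde y$ in $\Pi_0$ surjects onto
the automorphism group of $k(\tilde y)/k(y)$. It follows that
$I(\tilde y)\to I(y)$ is surjective. By our assumption, $J(\tilde y)$ then maps
isomorphically onto $I(y)$ if $y\in U$, and onto a Sylow $p$-subgroup of $I(y)$
otherwise. In particular, it is finite.

For $g\in G$, the set of points $y$ with $g\in I(y)$ is closed. We can
therefore partition $Y$ into finitely many irreducible locally closed subsets
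on which $I(y)$ is constant, each of which lies in $U$ or in $Y\setminus U$.
Let $\eta$ be the generic point of the subset containing $y$. Since $Y$ is
normal, the going-down theorem yields a point $\tilde\eta$ over $\eta$ which
specializes to $\tilde y$. We then have $I(\tilde\eta)\subset I(\tilde y)$. By
the first paragraph, $J(\tilde\eta)$ and $J(\tilde y)$ have the same order. They
are thus equal if $y\in U$, and conjugate by Sylow's theorem otherwise. The
lemma follows because all points over $\eta$ are conjugate.
\end{proof}

\begin{prop}\label{prop:Finite}
Let $X$ be a dense open subset of a projective variety $\ov X$ with function
field $K$. Let $(Y_1,E_1)$ be a good pair and $Y_1\to\ov X$ a generically
{\'e}tale alteration such that $Y_1\setminus E_1$ is the inverse image of $X$.
Let $\rho\colon G_K\surj Q$ be a profinite quotient whose restriction to
$G_{k(Y_1)}$ factors through $\pit(Y_1\setminus E_1)$. Then the groups
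$\rho(N_w)$, for $w$ divisorial, are finite and fall into finitely many
conjugacy classes in $Q$.
\end{prop}
\begin{proof}
Let $M_0$ be the Galois closure of $k(Y_1)/K$ and $G=\Gal(M_0/K)$. The
conjugates of $\Spec(M_0)\to Y_1$ define a map
$\Spec(M_0)\to\prod_{g\in G}Y_1$. We let $Y$ be the normalization of the
closure of its image. This is a normal projective model of $M_0$ with an action
of $G$ and a morphism $Y\to Y_1$. The inverse image $U\subset Y$ of $X$ is
$G$-stable.

Let $L$ be the fixed field of ${\rm Ker}(\rho)$ and put $M=LM_0$. We use the
notations of Lemma~\ref{lem:Strata}. The group $\Pi_0$ injects into
$\Gal(Lk(Y_1)/k(Y_1))$, and $\wt Y$ maps equivariantly to the normalization of
$Y_1$ in $Lk(Y_1)$. Hence $I(\tilde y)\cap\Pi_0$ injects into the inertia group
of the image of $\tilde y$. The latter group has order prime to $p$ by (T1),
and it is trivial over $Y_1\setminus E_1$. Thus Lemma~\ref{lem:Strata} applies.

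Now let $w$ be a divisorial valuation of $K$. An extension of $w$ to $M$ has a
center $\tilde y\in\wt Y$, because $Y$ is proper and $\wt Y$ is integral over
$Y$. The image of $I_w$ in $\Pi$ lies in $I(\tilde y)$. Moreover, $\tilde y$
lies over $U$ exactly when $w$ has a center on $X$. The image of $N_w$ in $\Pi$
is therefore contained in a conjugate of $J(\tilde y)$. A finite group has
finitely many subgroups and $Q$ is a quotient of $\Pi$, so the proposition
follows.
\end{proof}

\subsection{Construction of the compactification}

\begin{defn}
A normal projective compactification $X\subset\ov X$ is \emph{detecting} if the
following holds for every algebraically closed extension $k'/k$. Every
homomorphism from $G_{k'(X)}$ to a finite group which is admissible at all
prime divisors of $\ov X_{k'}$ is admissible. Admissibility is taken here with
respect to $X_{k'}$.
\end{defn}

\begin{thm}\label{thm:Detect}
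For every variety $X$, there is a proper birational morphism $X'\to X$ such
that $X'$ has a detecting compactification. If $X$ is smooth and
quasi-projective, one can take $X'=X$.
\end{thm}
\begin{proof}
Using Chow's lemma, normalization and Lemma~\ref{lem:Funct}(3), we can assume
that $X$ has a normal projective compactification $\ov X_0$ whose boundary is
the support of a Cartier divisor. This does not change $X$ if it is smooth and
quasi-projective. By \cite[Theorem~4.1]{dJ}, there is a generically {\'e}tale
alteration $Y_1\to\ov X_0$ such that $Y_1$ and the reduced inverse image $E_1$
of the boundary form a good pair.

{\bf Step 1:} We first find a finite set of test valuations. Only finitely many
prime divisors of $Y_1$ are contracted in $\ov X_0$. Let $W_1$ be the set of
their restrictions to $K=k(X)$. These are divisorial valuations. Let
$\rho_1\colon G_K\surj Q$ be the maximal quotient which is admissible at $W_1$
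and at the prime divisors of $\ov X_0$. Its restriction to $G_{k(Y_1)}$ is
unramified at the prime divisors of $Y_1\setminus E_1$ and tame along $E_1$. It
therefore factors through $\pit(Y_1\setminus E_1)$.

By Proposition~\ref{prop:Finite}, there is a finite set $W_2$ of divisorial
valuations such that every $\rho_1(N_w)$ is conjugate to $\rho_1(N_v)$ for some
$v\in W_2$. Put $W=W_1\cup W_2$. Suppose that $\rho$ is admissible at $W$ and
at the prime divisors of $\ov X_0$. Then it factors through $Q$ and kills all
the groups $\rho_1(N_w)$. Hence it is admissible.

{\bf Step 2:} By Zariski's lemma \cite[Lemma~2.45]{KM}, a divisorial valuation
becomes a prime divisor after we blow up the closure of its center finitely
many times and normalize. It remains a prime divisor on all higher normal
models. We apply this to the members of $W$ and get a normal projective model
$\ov X\to\ov X_0$. We let $X'$ be the inverse image of $X$.

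If $X$ is smooth, we apply the procedure only to the members of $W$ which have
no center on $X$, so that $X'=X$. By purity, admissibility at the other members
follows from admissibility at the prime divisors of $X$. In both cases, Step~1
shows that $\ov X$ has the required property for $k'=k$.

{\bf Step 3:} Let $k'/k$ be algebraically closed and put $K'=k'(X)$. Let
$\rho'\colon G_{K'}\to H$ be a homomorphism to a finite group which is
admissible at the prime divisors of $\ov X_{k'}$. The above construction
commutes with extension of the ground field. As in Step~1, the restriction of
$\rho'$ to $G_{k'(Y_1)}$ thus factors through $\pit((Y_1\setminus E_1)_{k'})$.
By (T2), there is a finite Galois extension $L/K$ such that $\rho'$ is trivial
on $G_{LK'}$. Since $\Gal(LK'/K')=\Gal(L/K)$, we see that $\rho'$ comes from a
homomorphism $\rho\colon G_K\to H$.

For a prime divisor $D$ of $\ov X$, Lemma~\ref{lem:Inertia} applies to the
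local rings at $D$ and $D_{k'}$. Hence $\rho$ is admissible at $D$. It is then
admissible by Step~2, and $\rho'$ is admissible by Lemma~\ref{lem:Funct}.
\end{proof}

The smooth case of this theorem proves Theorem~\ref{thm:Main-2}. We also record
the following consequence of the proof.

\begin{cor}\label{cor:BC}
For every variety $X$ and every algebraically closed extension $k'/k$, the map
$\pib(X_{k'})\to\pib(X)$ is an isomorphism.
\end{cor}
\begin{proof}
The map is surjective because $G_{k'(X)}\to G_{k(X)}$ is so. By Step~3 above,
every finite quotient of $\pib(X_{k'})$ factors through $\pib(X)$. This proves
injectivity.
\end{proof}

\section{The Lefschetz theorem}\label{sec:Lef}
In this section, we shall prove Theorems~\ref{thm:Main-1} and~\ref{thm:Main-3}.
We fix a variety $X$ of dimension $d\ge2$, a detecting compactification
$X\subset\ov X$ and a closed embedding $\ov X\subset\P^N_k$. We let $\G$ be the
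Grassmannian of linear subspaces of codimension $d-2$ in $\P^N_k$. For a
geometric point $t$ of $\G$, we write $\ov S_t$ and $S_t$ for the corresponding
sections of $\ov X$ and $X$.

We shall use Bertini's irreducibility theorem in the following form
\cite[Th{\'e}or{\`e}me~6.10]{Jou}. If $V\to\P^n$ is a dominant morphism from a
variety and $n\ge1$, then the inverse image of the geometric generic line is
irreducible.

\subsection{The generic section}

\begin{prop}\label{prop:Generic}
Let $\bar\eta$ be a geometric generic point of $\G$. Then
$\pib(S_{\bar\eta})\to\pib(X)$ is an isomorphism.
\end{prop}
\begin{proof}
The surface $S_{\bar\eta}$ is integral by Bertini's theorem, and it dominates
$X$. The map is therefore defined by Lemma~\ref{lem:Funct}. By
Corollary~\ref{cor:BC}, we can assume that $d\ge3$, and we are free to enlarge
the algebraically closed fields over which $X$ and $S_{\bar\eta}$ are
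considered.

{\bf Step 1:} We set up a fibration in curves. Let $h_1,\ldots,h_d$ be linear
forms whose coefficients are algebraically independent over $k$. Let $k_1$ be
the algebraic closure of the field generated by these coefficients, and put
$K_1=k_1(X)$. The hyperplanes $h_i=0$ meet $\ov X_{k_1}$ transversally in a
nonempty finite subset $Z$ of $(X_\reg)_{k_1}$. We fix a point $z\in Z$ and
consider the morphism
\[
f=(h_1:\cdots:h_d)\colon\ov X_{k_1}\setminus Z\to B:=\P^{d-1}_{k_1}.
\]
The closure of any fiber of $f$ meets one of the hyperplanes $h_i=0$ only in
$Z$. Hence the fibers have dimension at most one, and $f$ is dominant.

Let $F=k_1(B)$. Let $\G_1$ be the variety of lines in $B$, let $\Omega$ be an
algebraic closure of $k_1(\G_1)$, and let $m\subset B_\Omega$ be the generic
line. Its function field $F'=\Omega(m)$ contains $F$. The generic point of $B$
and the line $m$ determine linear sections $\ov C\subset\ov X_F$ and
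$\ov S\subset\ov X_\Omega$ of dimensions one and two. Both contain $Z$. Both
lie over the generic points of the corresponding Grassmannians over $k$. Since
$\ov X$ is normal, it follows from Bertini's theorem that $\ov C$ is a smooth
and geometrically connected curve and that $\ov S$ is an integral surface. Let
$C$ and $S$ be their intersections with $X$. Then
\[
F(C)=K_1,\qquad F'(C_{F'})=\Omega(S),\qquad z\in C(F),\qquad
z\in S_\reg(\Omega).
\]

We have to show that $\pib(S)\to\pib(X_{k_1})$ is an isomorphism. We apply the
irreducibility theorem to the connected finite {\'e}tale covers of the dense
smooth open subsets of $X_{k_1}\setminus Z$ and of $B$. This shows that the two
maps
\begin{equation}\label{eqn:Surj}
G_{\Omega(S)}\to G_{K_1}\quad\text{and}\quad G_{F'}\to G_F
\end{equation}
are surjective. In particular, $\pib(S)\to\pib(X_{k_1})$ is surjective. It
remains to show that every homomorphism $\rho\colon\pib(S)\to H$ to a finite
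group factors through $\pib(X_{k_1})$.

{\bf Step 2:} We show that $\rho$ comes from $G_{K_1}$. Put
$\Gamma=\pit(C_{\ov F},z)$. The point $z$ splits the exact sequence
\[
1\to\pi_1(C_{\ov F})\to\pi_1(C)\to G_F\to1.
\]
The kernel of $\pi_1(C_{\ov F})\to\Gamma$ is normal in $\pi_1(C)$, so we obtain
a quotient $\Gamma\rtimes G_F$ of $\pi_1(C)$. We can do the same over $F'$, and
the group $\Gamma$ does not change by (T2). This yields a commutative diagram
\begin{equation}\label{eqn:Square}
\begin{array}{ccc}
G_{\Omega(S)}&\surj&\Gamma\rtimes G_{F'}\\
\downarrow&&\downarrow\\
G_{K_1}&\surj&\Gamma\rtimes G_F,
\end{array}
\end{equation}
whose right vertical arrow is the identity on $\Gamma$.

The closed points of $\ov C_{F'}$ define divisorial valuations of
$\Omega(S)/\Omega$, and those of $C_{F'}$ have centers on $S$. Thus $\rho$ is
unramified on $C_{F'}$ and tame at its boundary. It therefore factors through
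$\Gamma\rtimes G_{F'}$. On the other hand, $\rho$ defines a finite {\'e}tale
cover of $S_\reg$ by purity. The composite
$\Spec(F')\xrightarrow{z}C_{F'}\to S$ factors through the point
$z\in S_\reg(\Omega)$, over which this cover splits. Hence $\rho$ is trivial on
the factor $G_{F'}$.

It follows that $\rho(\sigma\gamma\sigma^{-1})=\rho(\gamma)$ for all
$\gamma\in\Gamma$ and $\sigma\in G_{F'}$. By \eqref{eqn:Surj}, the same holds
for all $\sigma\in G_F$. The rule $(\gamma,\sigma)\mapsto\rho(\gamma)$ thus
defines a homomorphism $\Gamma\rtimes G_F\to H$. Using \eqref{eqn:Square}, we
get a homomorphism $\tilde\rho\colon G_{K_1}\to H$ whose pull-back to
$G_{\Omega(S)}$ is $\rho$.

{\bf Step 3:} We show that $\tilde\rho$ is admissible. Since $\ov X$ is
detecting, it suffices to check this at a prime divisor $D$ of $\ov X_{k_1}$.
Consider the incidence variety
\[
V=\{(x,\ell)\in(\ov X_{k_1}\setminus Z)\times\G_1\mid f(x)\in\ell\}.
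\]
It is a projective bundle over $\ov X_{k_1}\setminus Z$, and its geometric
generic fiber over $\G_1$ is $\ov S\setminus Z$. Let $\wt D\subset V$ be the
inverse image of $D$. The set $f(D\setminus Z)$ has dimension at least $d-2$, so
a general line of $B$ meets it. In other words, $\wt D$ dominates $\G_1$.

The valuation of $\wt D$ is therefore trivial on $k_1(\G_1)$. It extends to a
divisorial valuation $w'$ of $\Omega(S)/\Omega$, which has a center on $S$ if
$D$ meets $X_{k_1}$. Lemma~\ref{lem:Inertia} applies to the local rings at $D$
and $\wt D$. The field $\Omega(S)$ is obtained from $k_1(V)$ by a separable
extension of constants, which is unramified at $\wt D$, followed by a purely
inseparable extension. Neither changes the inertia groups. We conclude that
$I_{w'}\to I_D$ and $P_{w'}\to P_D$ are surjective. Since $\rho(N_{w'})=1$, we
get $\tilde\rho(N_D)=1$. This finishes the proof.
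\end{proof}

\subsection{Sections over the ground field}
Suppose that $S_t$ is integral and meets $X_\reg$. We then have a homomorphism
\begin{equation}\label{eqn:Restr}
G_{k(S_t)}\to\pi_1(X_\reg)\to\pib(X).
\end{equation}

\begin{thm}\label{thm:Lef}
There is a dense open subset $\G^\circ\subset\G$ such that, for every
$t\in\G^\circ(k)$, the map \eqref{eqn:Restr} is defined and induces an
isomorphism $\pib(S_t)\cong\pib(X)$.
\end{thm}
\begin{proof}
Let $\bar\eta$ be the spectrum of an algebraic closure of $k(\G)$. By
resolution of singularities for surfaces, there are a good pair
$(\Sigma,\Delta)$ over $\bar\eta$ and a birational morphism
$\Sigma\to\ov S_{\bar\eta}$ such that $\Sigma\setminus\Delta$ is the inverse
image of $S_{\bar\eta}$. These data spread out over a smooth variety $T$ with a
dominant morphism to $\G$. After shrinking $T$, we get a smooth projective
family $\Sigma_T\to T$ and a relative strict normal crossing divisor $\Delta_T$
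with complement $\sU$. We can also assume for all $t\in T(k)$ that $S_t$ is
integral and meets $X_\reg$, and that $\sU_t\to S_t$ is proper and birational.
We let $\G^\circ$ be a dense open subset of the image of $T$.

The morphism $\sU\to X$ is dominant and $\sU$ is smooth. By
Lemma~\ref{lem:Funct}, every finite quotient of $\pib(X)$ defines a finite
{\'e}tale cover of $\sU$ which is tame along $\Delta_T$. Fix $t\in T(k)$ and
let $\widehat\sU$ be the base change of $\sU$ to the completed local ring of
$T$ at $t$. Using (T2) and (T3), we get homomorphisms
\[
\pib(S_{\bar\eta})=\pit(\sU_{\bar\eta})\surj\pit(\widehat\sU)\to\pib(X).
\]
Their composite is an isomorphism by Proposition~\ref{prop:Generic}. As the
first arrow is surjective, both are isomorphisms. Finally, we have
$\pib(S_t)=\pit(\sU_t)\cong\pit(\widehat\sU)$ by Lemma~\ref{lem:Funct}(3) and
(T3). The resulting isomorphism $\pib(S_t)\to\pib(X)$ is induced by
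\eqref{eqn:Restr}, because our covers of $\sU$ are pulled back from $X_\reg$
over the inverse image of $X_\reg$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:Main-1} and~\ref{thm:Main-3}}
Let $X$ be as in Theorem~\ref{thm:Main-1}. It has a detecting compactification
by Theorem~\ref{thm:Detect}. A general section $S_t$ is smooth, so that
$\pib(S_t)=\pit(S_t)$. Theorem~\ref{thm:Main-1} now follows from
Theorem~\ref{thm:Lef}.

Next, let $X$ be any variety. We claim that
$\pib(X)\cong\pit(\Sigma\setminus\Delta)$ for a good pair $(\Sigma,\Delta)$ of
dimension two, with $\Delta=\emptyset$ if $X$ is proper. If $\dim(X)\le1$, we
take the product of a good compactification of the normalization of $X$ with a
projective space. Otherwise, Theorem~\ref{thm:Detect} and
Lemma~\ref{lem:Funct}(3) allow us to assume that $X$ has a detecting
compactification. We choose $S_t$ as in Theorem~\ref{thm:Lef} and resolve the
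pair $(\ov S_t,\ov S_t\setminus S_t)$. This proves the claim. We obtain the two
parts of Theorem~\ref{thm:Main-3} by taking $X$ to be smooth and to be a proper
model of $K$, respectively. \qed

\subsection{Necessity of choosing the compactification}\label{sec:Example}
Let $p=2$ and let $A$ be an abelian threefold. Put $\ov X=A/\{\pm1\}$ and
$X=(A\setminus A[2])/\{\pm1\}$. Then $X$ is smooth and $\ov X\setminus X$ is
finite. The involution acts trivially on the exceptional divisor of the blow-up
of $A$ at the origin. The {\'e}tale double cover $A\setminus A[2]\to X$ is
therefore not tame, although $\ov X$ has no boundary divisor. Thus
Theorem~\ref{thm:Main-2} fails for this compactification.

A general hyperplane section $S$ of $\ov X$ is a smooth projective surface
contained in $X$. Its inverse image $S'$ is a connected ample divisor in $A$,
and $\pi_1(S')\to\pi_1(A)=\pi_1(A\setminus A[2])$ is surjective. Hence
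$\pit(S)=\pi_1(S)\to\pi_1(X)$ is surjective. Since $\pi_1(X)\to\pit(X)$ is not
injective, neither is $\pit(S)\to\pit(X)$. Thus Theorem~\ref{thm:Main-1} fails
for this compactification as well.

\section{Universally closed stacks}\label{sec:Stacks}
In this section, we shall prove Theorem~\ref{thm:Main-4}. We fix a connected
algebraic stack $\sX$ which is of finite type and universally closed over $k$,
and a smooth surjection $U\to\sX$ from an affine scheme. We refer to
\cite{Noohi} for the fundamental group of a stack.

\subsection{A uniform valuative criterion}

\begin{lem}\label{lem:Val}
Let $F/k$ be finitely generated and $x\in\sX(F)$. Then there is a finite
extension $F'/F$ such that $x_{F'}$ extends to every valuation ring of $F'/k$.
In particular, the pull-back to $F'$ of any finite {\'e}tale cover of $\sX$ is
unramified at all valuations of $F'/k$.
\end{lem}
\begin{proof}
Choose an {\'e}tale surjection $P\to U\times_\sX\Spec(\ov F)$ from an affine
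scheme of finite type over $\ov F$. Let $R$ be a valuation ring of $\ov F/k$.
We claim that some point of $P(\ov F)$ maps into the subset $U(R)$ of
$U(\ov F)$.

This is clear if $R=\ov F$. Otherwise, the valuative criterion for universal
closedness \cite[Morphisms of Algebraic Stacks]{SP} gives a valued extension
$(F'',R'')$ of $(\ov F,R)$ such that $x_{F''}$ extends to $R''$. We can take
$F''$ algebraically closed. Then $R''$ is strictly henselian, and the extension
of $x_{F''}$ lifts to $U$. Hence some point of $P(F'')$ maps into $U(R'')$. This
is an existential statement in the language of valued fields, with parameters
in $\ov F$. The claim thus follows from the model completeness of algebraically
closed nontrivially valued fields \cite{Robinson}.

For a given point of $U(\ov F)$, the valuation rings containing its coordinates
form an open subset of the Riemann-Zariski space of $\ov F/k$. This space is
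quasi-compact. We can therefore find lifts $u_1,\ldots,u_n\in U(\ov F)$ of $x$
such that, for every $R$, one of them lies in $U(R)$. It suffices to take $F'$
so large that the points $u_i$ and the isomorphisms of their images with $x$
are defined over $F'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Main-4}(1)}
As in \cite{LSS}, we use the van Kampen theorem
\cite[Expos{\'e}~IX, Th{\'e}or{\`e}me~5.1]{SGA1}. Its proof uses only effective
descent for finite {\'e}tale covers, and so it applies to stacks and algebraic
spaces. Smooth surjections, proper surjections and their composites are of
effective descent \cite[Expos{\'e}~IX, \S~4]{SGA1}. The schemes in our descent
diagram will not be proper, and we need the following lemma to deal with this.

\begin{lem}\label{lem:Image}
Let $V\to P$ be a morphism from a connected algebraic space of finite type over
$k$ to a projective variety. Then the image of $\pi_1(V)\to\pi_1(P)$ is
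finitely generated.
\end{lem}
\begin{proof}
Let $V_1,\ldots,V_n$ be the components of the normalization of an affine
{\'e}tale cover of $V$. By the van Kampen theorem, $\pi_1(V)$ is generated by
the images of the groups $\pi_1(V_a)$ and finitely many further elements. Each
$V_a$ has a normal projective compactification $\ov V_a$ to which the map to $P$
extends. Since $\pi_1(V_a)\to\pi_1(\ov V_a)$ is surjective, these two groups
have the same image in $\pi_1(P)$. This image is finitely generated by
\cite[Expos{\'e}~X, Th{\'e}or{\`e}me~2.9]{SGA1}.
\end{proof}

We apply Lemma~\ref{lem:Val} to the generic point of each irreducible component
$U_i$ of $U$. By \cite[Theorem~4.1]{dJ}, there is an alteration $T_i\to U_i$
such that $k(T_i)$ contains the resulting field $F'$ and $T_i$ has a smooth
projective compactification $\ov T_i$. By purity, $\pi_1(T_i)\to\pi_1(\sX)$
factors through the quotient $Q_i=\pi_1(\ov T_i)$. The latter group is finitely
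presented by \cite{ESS}.

Put $T=\coprod_iT_i$. The morphism $T\to\sX$ is of effective descent. The
algebraic spaces $T\times_\sX T$ and $T\times_\sX T\times_\sX T$ are of finite
type over $k$, and so have finitely many connected components. Let $V_j$ run
through the components of $T\times_\sX T$. The van Kampen theorem presents
$\pi_1(\sX)$ by the groups $\pi_1(T_i)$ and one generator $e_j$ for each $j$.
Apart from finitely many relations, one only has to impose
\begin{equation}\label{eqn:Edge}
e_j\,a_j(\gamma)=b_j(\gamma)\,e_j\qquad\text{for all }\gamma\in\pi_1(V_j).
\end{equation}
Here $a_j$ and $b_j$ are induced by the two projections $V_j\to T_i$ and
$V_j\to T_{i'}$.

We can replace each $\pi_1(T_i)$ by $Q_i$ in this presentation, since the
kernel of $\pi_1(T_i)\to Q_i$ dies in $\pi_1(\sX)$. The relation
\eqref{eqn:Edge} then depends only on the image of $\gamma$ in
$Q_i\times Q_{i'}=\pi_1(\ov T_i\times\ov T_{i'})$. It suffices to impose it on
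generators of the image of $\pi_1(V_j)$, and there are finitely many such
generators by Lemma~\ref{lem:Image}. Hence $\pi_1(\sX)$ is finitely presented.
\qed

\subsection{Proof of Theorem~\ref{thm:Main-4}(2)}
We now assume that $\sX$ is smooth and put $\Pi=\pi_1(\sX)$. A dense open
substack of $\sX$ is a gerbe over a variety \cite[Tag~06RC]{SP}. Let $K$ be the
function field of this variety and $\sG\to\Spec(K)$ the generic fiber of the
gerbe. The map $\pi_1(\sG)\to\Pi$ is surjective because $\sX$ is normal. There
is an exact sequence
\[
1\to\pi_1(\sG_{\ov K})\to\pi_1(\sG)\to G_K\to1.
\]
Its first term is finite, as it is the component group of the automorphism
group of a geometric point of $\sG$.

Let $w$ be a divisorial or the trivial valuation of $K$. We let
$L_w\subset\Pi$ be the image of the inverse image of $I_w$ in $\pi_1(\sG)$. We
shall call these subgroups and their conjugates the \emph{local groups} of
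$\sX$.

\begin{lem}\label{lem:Local-finite}
The local groups are finite and fall into finitely many conjugacy classes.
\end{lem}
\begin{proof}
The local group $A$ of the trivial valuation is a finite normal subgroup of
$\Pi$, and there is a surjection $\rho\colon G_K\surj\Pi/A$. The group $L_w$ is
the inverse image of $\rho(I_w)$ in $\Pi$.

The gerbe $\sG$ has a point over a finite extension of $K$. By
Lemma~\ref{lem:Val}, $\rho$ therefore becomes unramified at all valuations over
a finite extension $F'$ of $K$. Purely inseparable extensions change neither
Galois nor inertia groups, so we can assume that $F'/K$ is separable. Choose a
projective model $\ov X$ of $K$ and a generically {\'e}tale alteration
$Y_1\to\ov X$, with $Y_1$ smooth and projective and $k(Y_1)\supset F'$. By
purity, the restriction of $\rho$ to $G_{k(Y_1)}$ factors through $\pi_1(Y_1)$.
We conclude by Proposition~\ref{prop:Finite}, applied with $X=\ov X$.
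\end{proof}

\begin{lem}\label{lem:Local-trivial}
If all local groups of $\sX$ are trivial, then $\Pi\cong\pinr(K)$.
\end{lem}
\begin{proof}
The assumption says that $\pi_1(\sG)\surj\Pi$ factors through $\pinr(K)$.
Conversely, a finite quotient of $\pinr(K)$ defines a finite {\'e}tale cover of
a dense open substack of $\sX$. By Lemma~\ref{lem:Funct}(1), its pull-back is
unramified at all prime divisors of the smooth scheme $U$. It thus extends to
$U$ by purity. The descent datum extends as well, because $U\times_\sX U$ is
normal. Hence the cover extends to $\sX$. This shows that $\pinr(K)\to\Pi$ is
injective.
\end{proof}

By Lemma~\ref{lem:Local-finite}, there is an open normal subgroup
$\Pi'\subset\Pi$ which meets every local group trivially. Let $\sX'\to\sX$ be
the corresponding cover, with Galois group $H$. By Serre's construction
\cite[\S~20]{Serre}, there is a simply connected smooth projective variety $Y$
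on which $H$ acts freely. We put
\[
\sX''=[(\sX'\times Y)/H].
\]
This stack is smooth, connected and universally closed. Since
$\pi_1(\sX'\times Y)=\pi_1(\sX')$, the projection $\sX''\to\sX$ induces an
isomorphism $\pi_1(\sX'')\cong\Pi$.

By Lemma~\ref{lem:Funct}(1), every local group of $\sX''$ is contained in a
local group of $\sX$. On the other hand, the $H$-cover $\sX'\times Y\to\sX''$ is
the pull-back of the {\'e}tale cover $Y\to Y/H$ of a proper variety. Every local
group of $\sX''$ therefore maps trivially to $H$, that is, it lies in $\Pi'$. We
conclude that all local groups of $\sX''$ are trivial. By
Lemma~\ref{lem:Local-trivial}, we have $\Pi\cong\pinr(K'')$ for a finitely
generated extension $K''$ of $k$. An application of
Theorem~\ref{thm:Main-3}(2) finishes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AHLS} P. Achinger, K. H{\"u}bner, M. Lara, J. Stix,
\emph{Tame fundamental groups of rigid spaces}, arXiv:2608.12601.

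\bibitem{CM} C. Chowdhury, L. Modin,
\emph{Fundamental groups of proper algebraic stacks are finitely presented},
arXiv:2609.17255.

\bibitem{dJ} A. J. de Jong,
\emph{Smoothness, semi-stability and alterations},
Publ. Math. IH{\'E}S {\bf 83} (1996), 51--93.

\bibitem{Drinfeld} V. Drinfeld,
\emph{On a conjecture of Deligne}, Mosc. Math. J. {\bf 12} (2012), 515--542.

\bibitem{EK} H. Esnault, L. Kindler,
\emph{Lefschetz theorems for tamely ramified coverings},
Proc. Amer. Math. Soc. {\bf 144} (2016); arXiv:1509.08160.

\bibitem{ESS} H. Esnault, M. Shusterman, V. Srinivas,
\emph{Finite presentation of the tame fundamental group},
Selecta Math. {\bf 28} (2022); arXiv:2102.13424.

\bibitem{GM} M. Goresky, R. MacPherson,
\emph{Stratified Morse theory}, Springer, 1988.

\bibitem{SGA1} A. Grothendieck,
\emph{Rev{\^e}tements {\'e}tales et groupe fondamental (SGA 1)},
Lecture Notes in Math. {\bf 224}, Springer, 1971.

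\bibitem{SGA2} A. Grothendieck,
\emph{Cohomologie locale des faisceaux coh{\'e}rents et th{\'e}or{\`e}mes de
Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem{HT} K. H{\"u}bner, M. Temkin,
\emph{Largeness of the wild locus}, arXiv:2610.11864.

\bibitem{Jou} J.-P. Jouanolou,
\emph{Th{\'e}or{\`e}mes de Bertini et applications},
Progr. Math. {\bf 42}, Birkh{\"a}user, 1983.

\bibitem{KS} M. Kerz, A. Schmidt,
\emph{On different notions of tameness in arithmetic geometry},
Math. Ann. {\bf 346} (2010), 641--668.

\bibitem{KM} J. Koll{\'a}r, S. Mori,
\emph{Birational geometry of algebraic varieties},
Cambridge Univ. Press, 1998.

\bibitem{LSS} M. Lara, V. Srinivas, J. Stix,
\emph{Fundamental groups of proper varieties are finitely presented},
arXiv:2303.11161.

\bibitem{LO} M. Lieblich, M. Olsson,
\emph{Generators and relations for the {\'e}tale fundamental group},
Pure Appl. Math. Q. {\bf 6} (2010); arXiv:math/0703139.

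\bibitem{Noohi} B. Noohi,
\emph{Fundamental groups of algebraic stacks},
J. Inst. Math. Jussieu {\bf 3} (2004); arXiv:math/0201021.

\bibitem{Robinson} A. Robinson,
\emph{Complete theories}, North-Holland, 1956.

\bibitem{Serre} J.-P. Serre,
\emph{Sur la topologie des vari{\'e}t{\'e}s alg{\'e}briques en
caract{\'e}ristique $p$}, Symposium internacional de topolog{\'\i}a algebraica,
Mexico, 1958, 24--53.

\bibitem{SP} The Stacks Project Authors, \emph{The Stacks Project},
\url{https://stacks.math.columbia.edu}.

\bibitem{ZS} O. Zariski, P. Samuel,
\emph{Commutative algebra, Vol. II}, Van Nostrand, 1960.

\end{thebibliography}
\end{document}
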